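\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Js}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Cs}{$\mathrm{C}^*$-al\-ge\-bra}
\newcommand{\Css}{$\mathrm{C}^*$-sub\-al\-ge\-bra}
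\newcommand{\cone}{C_0((0,1])}
\newcommand{\Cinf}{C^{\otimes\infty}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Regular inclusions and $\Js$-absorption of nuclear \Cs s}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a separable nuclear \Cs\ absorbs the Jiang-Su algebra $\Js$ tensorially whenever it contains a regular \Css\ which does so. This extends the permanence of $\Js$-absorption for nuclear crossed products from amenable groups to Fell bundles over \'etale groupoids and inverse semigroups, to product systems, and to nuclear quotients of crossed products by arbitrary countable groups. No simplicity, unit, tracial condition or conditional expectation is required.
\end{abstract}

\section{Introduction}\label{Sec1}

In 2007, I. Hirshberg and W. Winter \cite{HW} proved that $\Js$-absorption passes to crossed products by automorphisms with the Rohlin property. Following work with H. Matui on strongly outer actions \cite{MS2}, Y. Sato \cite[Theorem 1.1]{Sat} found that no outerness is needed. He considered an action of a countable amenable group $G$ on a unital separable simple nuclear $\Js$-absorbing \Cs\ $A$. Assuming that the extremal traces of $A$ form a compact finite dimensional space and are all fixed, he proved that $A\rtimes G$ absorbs $\Js$. Such a crossed product is nuclear, and it is generated by elements which normalize $A$. We show that these two facts alone force the conclusion.

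A \Css\ $A\subset B$ is called {\it regular} if it contains an approximate unit of $B$ and the elements $n\in B$ with $nAn^*\cup n^*An\subset A$ generate $B$. Our main result reads as follows.

\begin{theorem}\label{ThmMain}
Let $B$ be a separable nuclear \Cs\ and $A$ a regular \Css\ of $B$. If $A\otimes\Js\cong A$, then $B\otimes\Js\cong B$.
\end{theorem}

Regularity and $\Js$-absorption both pass to quotients, so we obtain the next corollary.

\begin{corollary}\label{CorMain}
Let $A$ be a separable $\Js$-absorbing \Cs. Each of the following absorbs $\Js$ as soon as it is separable and nuclear:
\begin{enumerate}
\item a quotient of the full crossed product of $A$ by an action, or a twisted partial action, of an arbitrary countable group;
\item a quotient of the \Cs\ of a Fell bundle over an \'etale groupoid (Hausdorff or not) or over an inverse semigroup, where $A$ is the subalgebra supported on the units;
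\item a \Cs\ in which $A$ is a noncommutative Cartan subalgebra in the sense of \cite{Ex}.
\end{enumerate}
\end{corollary}

By \cite{Tak}, the nuclearity in (ii) is automatic when $A$ is nuclear and the groupoid is Hausdorff and amenable. According to \cite{OAI2}, separable nuclear $\Js$-absorbing \Cs s have nuclear dimension at most one, so this bound applies to all of these algebras.

The tracial hypotheses in Sato's theorem were weakened in \cite{Sz}, \cite{GHV}, \cite{Wo}, \cite{GGNV} and \cite{SW}, and were removed in a recent preprint of OpenAI \cite{OAI1}. E. Gardella \cite{Ga} then treated amenable actions of arbitrary countable groups on unital separable simple nuclear $\Js$-absorbing \Cs s. The last two papers are the closest to this one. Like \cite{Sat}, they find a copy of $\Js$ among the invariant central sequences of $A$. Theorem \ref{ThmMain} contains the resulting $\Js$-absorption of the crossed product. In its generality, however, the central sequences of $B$ which lie in $A$ need not contain $\Js$ (Remark \ref{RemSharp}), and we have to build central sequences from elements of $B$. No result of \cite{OAI1}, \cite{OAI2} or \cite{Ga} enters the proof.

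As in \cite{MS3} and \cite{Sat}, we split the unit into a tracially large cone and a small remainder. Our cone carries a free circular family whose translates have central covariance. Central limit theorems over commuting central copies were brought to this subject in \cite{OAI1}, with Gaussian limits, and were combined with amenability weights in \cite{Ga}. Our free limit uses the moment method of \cite{Sp}, and the Fock space model is of the kind studied in \cite{Sh}. The weights are extracted from the nuclearity of $B$ in the manner of \cite{AD}. For the remainder we use Haagerup's device of turning sums into single elements \cite{Haa}, as adapted to $\Js$ by Ozawa \cite{Oz}, and a convexity argument in the spirit of \cite{KR2}.

\bigskip

\noindent We close this section with our conventions. Fix a free ultrafilter $\omega$ on $\N$ and write $D^\omega$ for the norm ultrapower of a \Cs\ $D$. For a separable \Css\ $A\subset D$, put
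\[F(A,D)=(D^\omega\cap A')/\{x\in D^\omega\ |\ xA=Ax=0\},\qquad F(A)=F(A,A).\]
These are unital \Cs s \cite{Kir}. The algebra $A$ absorbs $\Js$ if and only if $\Js$ embeds unitally into $F(A)$, if and only if each dimension drop algebra $I_{n,n+1}$ maps unitally into $F(A)$, see \cite[Proposition 2.2]{TW2} and \cite[Proposition 5.1]{Na}. Among separable \Cs s, $\Js$-absorption passes to ideals, quotients, extensions, inductive limits and stably isomorphic algebras \cite{TW1}. We write $\precsim$ for Cuntz subequivalence and $[a]$ for Cuntz classes. The Cuntz semigroup of a $\Js$-absorbing algebra is almost unperforated \cite{Ror}.

A {\it $G$-algebra} is a \Cs\ $C$ with an action of a countable group $G$. All actions are denoted by $\alpha$, and $C^G$ is the fixed point algebra. For unital $C$, we let $\Cinf$ be the infinite maximal tensor power with the diagonal action, and $c^{(j)}$ the copy of $c\in C$ in the $j$-th factor. The identity function in $\cone$ is denoted by $\id$, and $G$ acts trivially on $\cone$ and on the compact operators $\K$.

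We use two standard devices. The first is Kirchberg's {\it $\varepsilon$-test} \cite[Lemma 3.1]{KR}: countably many norm relations in bounded variables can be solved in an ultrapower once each finite set of them can be solved approximately. It applies to relations in $F(A)$, which are tested by multiplying with elements of $A$. In particular, a separable unital $G$-subalgebra of $F(A)^\omega$ maps unitally and equivariantly into $F(A)$, and the map can be taken to fix the constant sequences. The second is {\it reindexing}: passing to a fast subsequence makes a separable set of central sequences commute with a given separable subset of the ultrapower, and preserves its relations. Thus a unital equivariant $*$-homomorphism $C\to F(A)$, with $C$ separable, yields one from $\Cinf$ into the relative commutant of any separable subset of $F(A)$.

\section{Weights on the cosets of the isotropy}\label{Sec2}

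We first replace the normalizers by a group of unitaries, using the algebra of kernels from \cite{Ab}. The group obtained is free, so its amenability is out of the question.

\begin{lemma}\label{LemReduction}
It suffices to prove Theorem \ref{ThmMain} when there are a countable group $G$ and a homomorphism $g\mapsto u_g$ into the unitary multipliers of $B$ such that
\begin{equation}\label{EqSetting}
u_gAu_g^*=A\quad(g\in G),\qquad B=\overline{\rm span}\,\{au_g\ |\ a\in A,\ g\in G\}.
\end{equation}
\end{lemma}
\begin{proof}
Choose normalizers $n_1,n_2,\dots$ which generate $B$, and put $X_i=\overline{\rm span}\,An_iA$. Then $n_i\in X_i$ and $X_iX_i^*\cup X_i^*X_i\subset A$. Let $G=\F_\infty$. For a reduced word $g$, let $B_g$ be the closed span of the corresponding product of the spaces $X_i$ and $X_i^*$, with $B_1=A$. We have $B_gB_h\subset B_{gh}$ and $B_g^*=B_{g^{-1}}$. Hence the spaces $B_{g^{-1}h}\otimes e_{g,h}$ span a dense subalgebra of a \Css\ $A_1\subset B\otimes\K(\ell^2G)$ which contains an approximate unit. Together with the left regular representation, this inclusion satisfies (\ref{EqSetting}).

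The ideal of $A_1$ generated by the corner $A\otimes e_{g,g}$ is stably isomorphic to $A$, and the sum of these ideals is dense. So $A_1$ absorbs $\Js$. Finally, $B$ absorbs $\Js$ if $B\otimes\K$ does.
\end{proof}

From now on $A\subset B$ is as in Theorem \ref{ThmMain} and satisfies (\ref{EqSetting}), and $\alpha_g=\Ad u_g$. Note that $A$ is exact and that there is a canonical unital $*$-homomorphism $F(A)^G\to F(B)$.

Let $C$ be a separable unital $G$-algebra. A {\it representation of $(B,C)$} consists of a nondegenerate representation of $B$ and a unital representation of $C$ on the same space, such that $C$ commutes with $A$ and $u_gcu_g^*=\alpha_g(c)$. Let $B[C]$ be the quotient of the full crossed product $(A\otimes_{\max}C)\rtimes G$ by the ideal generated by the kernel of $A\rtimes G\to B$. Its nondegenerate representations are the representations of $(B,C)$, and $C$ acts on it by multipliers. A unital equivariant $*$-homomorphism $C\to F(A)$ induces a $*$-homomorphism $B[C]\to B^\omega$ which is the diagonal embedding on $B$. Likewise, an equivariant $*$-homomorphism $\cone\otimes C\to F(A)$ induces one from $\cone\otimes B[C]$ into $B^\omega$.

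\begin{definition}
Let $B$ act nondegenerately on a separable Hilbert space $H$. An {\it isotropy datum} consists of an abelian von Neumann algebra $\cX\subset A'$ normalized by the $u_g$, and projections $p_g\in\cX$, such that
\[p_1=1,\quad p_{g^{-1}}=p_g,\quad p_gp_h\le p_{gh},\quad \alpha_k(p_g)=p_{kgk^{-1}},\quad p_gu_g\in\cX',\]
and such that $au_g\mapsto ap_gu_g$ extends to a completely positive contraction $\Phi:B\to\BB(H)$. We then denote by $N$ the von Neumann algebra generated by $A$, $\cX$ and the $p_gu_g$.
\end{definition}

One should think of $\{g\ |\ p_g=1\}$ as a random subgroup of $G$. The $u_g$ normalize $N$, and $\cX$ lies in the center $Z(N)$. The next proposition is the only place where we use more than the exactness of $B$.

\begin{proposition}\label{PropWeights}
For any isotropy datum the following hold.
\begin{enumerate}
\item $N'$ is injective.
\item There is a net of finitely supported functions $\zeta:G\to Z(N)_+$ such that the elements
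\[\gamma_k(\zeta)=\sum_{g,h\in G}\zeta_g\,p_{khg^{-1}}\,\alpha_k(\zeta_h)\]
satisfy $\gamma_1(\zeta)=1$, $0\le\gamma_k(\zeta)\le1$, and $\gamma_k(\zeta)\to1$ strongly for each $k\in G$.
\end{enumerate}
\end{proposition}
\begin{proof}
Enumerate $G$ and put $e_g=\prod_{h<g}(1-p_{hg^{-1}})$. This is the event that $g$ comes first in its right coset, so $\sum_ge_gp_{hg^{-1}}=1$ for each $h$. The matrix $(p_{hg^{-1}})_{g,h}$ is positive. Hence there is a Hilbert space $\widetilde H$ spanned by the ranges of isometries $V_g:H\to\widetilde H$ with $V_g^*V_h=p_{hg^{-1}}$, and $\widetilde H=\bigoplus_gV_ge_gH$. The formulas
\[\pi(a)V_g=V_ga,\qquad \pi(u_k)V_g=V_{kg}u_k\]
define a covariant representation of $A$ with $V_1^*\pi(au_k)V_1=\Phi(au_k)$, for which $V_1H$ is cyclic. It is therefore the minimal Stinespring dilation of $\Phi$, and in particular a representation of $B$. By nuclearity there is a conditional expectation $\Psi:\BB(\widetilde H)\to\pi(B)'$.

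Call a bounded function $f:G\to\cX'$ {\it compatible} if $p_{hg^{-1}}f(g)=p_{hg^{-1}}f(h)$ for all $g,h$. It then defines an operator $M_f$ with $M_fV_g=V_gf(g)$. For $y\in N'$ the function $g\mapsto\alpha_g(y)$ is compatible, and we let $R_y$ be its operator. This gives a $*$-homomorphism $R:N'\to\pi(B)'$ with $R_yV_1=V_1y$. Since $V_1p_gu_g=\pi(u_g)R_{p_g}V_1$, we have
\begin{equation}\label{EqCompress}
V_1^*\left(\pi(B)'\cap R(\cX)'\right)V_1\subset N'.
\end{equation}

(i) Extend $R$ to a unital completely positive map $\BB(H)\to\BB(\widetilde H)$, apply $\Psi$, average over the unitary group of the abelian algebra $R(\cX)$, and compress by $V_1$. By (\ref{EqCompress}) the composition is a conditional expectation onto $N'$.

(ii) Let $\cA$ be the algebra of compatible functions with values in $Z(N)$, with the action $(k\cdot f)(g)=\alpha_k(f(k^{-1}g))$. For $f\in\cA$, the function $\hat f(g)=\alpha_g(f(g^{-1}))$ also belongs to $\cA$. Set
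\[\Theta(f)=V_1^*\Psi(M_{\hat f})V_1.\]
As $M_{\hat f}$ commutes with $R(N')$, so does $\Psi(M_{\hat f})$. Thus $\Theta(f)\in N$, and $\Theta(f)\in Z(N)$ by (\ref{EqCompress}). For a constant function $z$ we have $M_{\hat z}=R_z$, so $\Theta$ is unital, positive and $Z(N)$-linear. The unitaries given by $U_kV_g=V_{gk^{-1}}$ lie in $\pi(B)'$, and $U_kM_{\hat f}U_k^*=M_{\widehat{k\cdot f}}$. It follows that
\[\Theta(k\cdot f)=V_k^*\Psi(M_{\hat f})V_k=\alpha_k(\Theta(f)).\]

Fix a faithful normal state $\nu$ of $Z(N)$. Let $m$ range over the finitely supported functions $G\to Z(N)_+$ with sum $1$, and write $\langle m,f\rangle=\sum_gm(g)f(g)$. For self-adjoint $f\in\cA$,
\[\nu(\Theta(f))\le\nu\left(\sup\nolimits_gf(g)\right)=\sup\nolimits_m\nu(\langle m,f\rangle).\]
The Hahn-Banach theorem gives a net $(m_i)$ with $\nu(\langle m_i,f\rangle)\to\nu(\Theta(f))$ for all $f$. Replacing $f$ by $zf$, we see that $\langle m_i,f\rangle\to\Theta(f)$ ultraweakly. By equivariance, $\langle k\cdot m_i,f\rangle$ has the same limit.

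Put $\bar m(g)=\sum_hp_{hg^{-1}}m(h)$. Then $\bar m\in\cA$, $\overline{k\cdot m}=k\cdot\bar m$, and $\langle m,f\rangle=\sum_ge_g\bar m(g)f(g)$. The map $f\mapsto(e_gf(g))_g$ identifies $\cA$ with $\prod_ge_gZ(N)$. So the normal functionals $\nu(\langle m_i-k\cdot m_i,\cdot\,\rangle)$ tend to $0$ weakly, and after taking convex combinations we may assume that
\[\nu\Big(\sum_ge_g\left|\bar m_i(g)-(k\cdot\bar m_i)(g)\right|\Big)\to0\qquad(k\in G).\]
For $m=m_i$, the function $\zeta_g=e_g\bar m(g)^{1/2}$ is finitely supported, and $\sum_hp_{khg^{-1}}\alpha_k(\zeta_h)=(k\cdot\bar m)(g)^{1/2}$. Hence
\[1-\gamma_k(\zeta)=\frac12\sum_ge_g\left(\bar m(g)^{1/2}-(k\cdot\bar m)(g)^{1/2}\right)^2\le\frac12\sum_ge_g\left|\bar m(g)-(k\cdot\bar m)(g)\right|,\]
which proves (ii).
\end{proof}

\section{Fock systems and central circular elements}\label{Sec3}

In this section we introduce a $G$-algebra $\cS$, which depends only on $G$, and show that $B$ acquires a central copy of $\Js$ inside $B[\cS]$.

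\begin{definition}
A {\it Fock system} in a unital $G$-algebra is a family of isometries $(v_i)_i$ such that
\[v_i^*\alpha_g(v_j)=\delta_{i,j}\,\kappa_i(g),\]
where each $\kappa_i(g)$ is self-adjoint and commutes with all $\alpha_h(v_j)$. We call $\kappa_i$ the {\it covariance} of $v_i$.

Let $\cT$ be the universal $G$-algebra generated by a Fock system $(\ell_k)_{k\in\Z\setminus\{0\}}$ whose members have a common covariance $\kappa$ with $\kappa(g)\ge0$ for all $g$. Let $\cS$ be its unital $G$-subalgebra generated by the elements $\ell_k+\ell_{-k}^*$.
\end{definition}

If $v_{\pm1},\dots,v_{\pm d}$ is a Fock system with common covariance $\lambda$ and $x_i=v_i+v_{-i}^*$, then orthogonality of the ranges gives
\begin{equation}\label{EqAverage}
\Big\|\frac1d\sum_{i=1}^dx_i^*\alpha_g(x_i)-\lambda(g)\Big\|\le3d^{-1/2}.
\end{equation}
In particular $\cS$ contains the central subalgebra $C(X)$ of $\cT$ generated by the $\alpha_h(\kappa(g))$.

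Without their translates, the $\ell_k$ generate $\mathcal O_\infty$, and the $\ell_k+\ell_{-k}^*$, $k\ge1$, generate the unital \Cs\ $S$ of a free circular system. The algebras $S$ and $\mathrm C^*_r(\F_\infty)$ embed unitally into each other \cite{VDN}. We need two facts: $\Js$ embeds unitally into $S$ \cite[Section 6.3]{Rob}, and $S$ embeds unitally into $\Js^\omega$ \cite[Theorem 4.1]{Oz}.

\begin{proposition}\label{PropCentral}
There is a unital embedding of $\Js$ into $F(B,B[\cS])$.
\end{proposition}

For the proof, enumerate $G=\{h_1,h_2,\dots\}$. The covariance of $\alpha_h(\ell_k)$ is $\kappa^h(g)=\alpha_h(\kappa(h^{-1}gh))$. We consider the decreasing sequence
\[\lambda_n(g)=\prod_{t=1}^n\kappa^{h_t}(g)^n\in C(X),\qquad n\in\N.\]

\begin{lemma}\label{LemWords}
\begin{enumerate}
\item For $n_1,\dots,n_d\in\N$ and $\varepsilon>0$, there is a Fock system $v_{\pm1},\dots,v_{\pm d}$ in $\cT$ such that $v_i$ and $v_{-i}$ have covariance $\lambda_{n_i}$, and $v_i+v_{-i}^*$ is within $\varepsilon$ of $\cS$.
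\item In any representation of $(B,\cS)$ on a separable space, $\cX=C(X)''$ and $p_g=\lim_n\lambda_n(g)$ form an isotropy datum, and $N$ commutes with $\cS$. In a representation of $(B,\cT)$ it commutes with $\cT$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $\lambda_{n_i}=\kappa^{g_1}\cdots\kappa^{g_l}$. Choose positive integers $k(s,t)$ for $s\le m$ and $t\le l$, all distinct, also for different $i$, and put
\begin{align*}
v_i&=m^{-1/2}\sum_{s=1}^m\alpha_{g_1}(\ell_{k(s,1)})\cdots\alpha_{g_l}(\ell_{k(s,l)}),\\
v_{-i}&=m^{-1/2}\sum_{s=1}^m\alpha_{g_l}(\ell_{-k(s,l)})\cdots\alpha_{g_1}(\ell_{-k(s,1)}).
\end{align*}
This is a Fock system with the required covariances. Replacing each $\ell_k$ by $\ell_k+\ell_{-k}^*$ in the formula for $v_i$ gives an element of $\cS$. In its expansion, a word vanishes if an adjoint is followed by an isometry. What remains is $v_i+v_{-i}^*$ and $l-1$ terms of the form $m^{-1/2}\sum_sa_sb_s^*$, where $(a_s)_s$ and $(b_s)_s$ are families of isometries with orthogonal ranges. Each such term has norm at most $m^{-1/2}$.

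(ii) At a point of $X$, the elements $\xi_h=\alpha_h(\ell_1)$ become unit vectors of a Hilbert space of isometries, and $\kappa^h(g)$ is the inner product of $\xi_h$ and $\xi_{gh}$. Thus $\lambda_n(g)$ decreases to the indicator function of the set where $\xi_{gh}=\xi_h$ for all $h$. At each point these $g$ form a subgroup. Since $\alpha_k(\kappa^h(g))=\kappa^{kh}(kgk^{-1})$, we also have $\alpha_k(p_g)=p_{kgk^{-1}}$.

From $|\xi_{gh}-\xi_h|^2=2-2\kappa^h(g)$ we get $\|\lambda_n(g)(\alpha_g(y)-y)\|\to0$, first for the generators $y$ of $\cT$ and then for all $y\in\cT$. So $p_gu_g$ commutes with $\cS$, and with $\cT$ when the latter is represented. Finally, by (i) and (\ref{EqAverage}), the map $au_g\mapsto a\lambda_n(g)u_g$ is a pointwise limit of maps $b\mapsto d^{-1}\sum_ix_i^*bx_i$, with $x_i\in\cS$, whose norms tend to $1$. Letting $n\to\infty$ we obtain $\Phi$.
\end{proof}

Full crossed products do not respect inclusions in general, so the following lemma is needed before we can compute norms in $\cT$.

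\begin{lemma}\label{LemInjective}
The canonical map $B[\cS]\to B[\cT]$ is injective.
\end{lemma}
\begin{proof}
Take a representation of $(B,\cS)$ on a separable space $H$, with the isotropy datum above. By Proposition \ref{PropWeights} (i), the $*$-homomorphism $\cS\to N'$ extends to a unital completely positive map $\cT\to N'$. Let $H_1\supset H$ be its Stinespring space, a completion of $\cT\odot H$. The algebra $\cT$ acts on the first factor and $N$ acts normally on the second. The subspace $H$ reduces $\cS$ and $N$, and the two actions of $C(X)$ coincide. In particular $p_g\alpha_g(y)=p_gy$ on $H_1$ for $y\in\cT$.

The matrix $(p_{g^{-1}h}u_{g^{-1}h})_{g,h}$ over $N$ is positive, as it equals $(u_g^*p_{hg^{-1}}u_h)_{g,h}$ on $H$. So there is a Hilbert space spanned by the ranges of isometries $W_g$, defined on $H_1$, with $W_g^*W_h=p_{g^{-1}h}u_{g^{-1}h}$. For $y\in A\cup\cT$ we have $W_g^*W_h\alpha_h^{-1}(y)=\alpha_g^{-1}(y)W_g^*W_h$. Hence
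\[\pi(y)W_g=W_g\alpha_g^{-1}(y),\qquad\pi(u_k)W_g=W_{kg}\]
defines a covariant representation of $A\otimes_{\max}\cT$. On $A\rtimes G$ it is the minimal Stinespring dilation of $\Phi:B\to N\subset\BB(H_1)$. Thus $\pi$ is a representation of $(B,\cT)$.

On $H$ define $V_g=(W_g|_H)u_g^*$. Then $V_g^*V_h=p_{hg^{-1}}$, $\pi(u_k)V_g=V_{kg}u_k$, and $\pi(y)V_g=V_gy$ for $y\in A\cup\cS$. For $\zeta$ as in Proposition \ref{PropWeights} (ii), $V=\sum_gV_g\zeta_g$ is an isometry, and
\[V^*\pi(ayu_k)V=ay\,\gamma_k(\zeta)\,u_k\to ayu_k\qquad(a\in A,\ y\in\cS)\]
strongly. So the given representation of $B[\cS]$ is weakly contained in $\pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropCentral}]
Let $D\subset B[\cS]\subset B[\cT]$ be the closed span of $B\cdot C(X)$. Let $\cF$ be a finite set of elements of the form $au_k$. For a finitely supported function $z:G\to D$ and an isometry $v\in\cT$ with covariance $\lambda_n$, set
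\[L=\sum_g\alpha_g(v)z_g,\qquad L'=\sum_gz_g^*\alpha_g(v).\]
The tuple
\begin{equation}\label{EqTuple}
\left((L^*bL)_{b\in\cF},\ (L'^*bL')_{b\in\cF},\ L^*L,\ L'^*L'\right)
\end{equation}
depends only on $n$ and $z$. We claim that the convex hull of these tuples has distance zero from the convex set of tuples $((b)_b,(b)_b,x,x')$ with self-adjoint $x,x'\le1$ in $B[\cT]$.

Otherwise the two sets are strictly separated by a functional, which is weakly continuous in some representation of $(B,\cT)$ on a separable space. Take $N$ and $\zeta$ for this representation. Since $N\subset D''$, Kaplansky's theorem lets $z_g$ tend to $\zeta_g$ boundedly and $*$-strongly. As $N$ commutes with $\cT$, both $L$ and $L'$ tend to $L_0=\sum_g\alpha_g(v)\zeta_g$. For $a\in A+\C1$,
\[L_0^*au_kL_0=a\sum_{g,h}\zeta_g\,\alpha_g(\lambda_n(g^{-1}kh))\,\alpha_k(\zeta_h)\,u_k\ \longrightarrow\ a\gamma_k(\zeta)u_k\qquad(n\to\infty).\]
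So $((b)_b,(b)_b,1,1)$ lies in the weak closure of both sets. This proves the claim.

Take a convex combination of tuples (\ref{EqTuple}), with data $(n_i,z^i)$ and coefficients $t_i$, which is close to the second set. Lemma \ref{LemWords} (i) provides a Fock system $(v_{\pm(i,j)})$, for $j$ up to any given bound, in which $v_{\pm(i,j)}$ have covariance $\lambda_{n_i}$. Put
\[L_j=\sum_{i,g}t_i^{1/2}\alpha_g(v_{(i,j)})z^i_g,\qquad L_{-j}=\sum_{i,g}t_i^{1/2}(z^i_g)^*\alpha_g(v_{-(i,j)}).\]
Distinct members $v,v'$ of the system satisfy $\alpha_g(v)^*(D+\C1)\alpha_h(v')=0$. Hence $L_j^*L_{j'}=0$ for $j\ne j'$, and up to arbitrarily small errors $\|L_j\|\le1$ and $L_j^*bL_j=b$ for $b\in\cF$. Moreover $L_j+L_{-j}^*$ can be made arbitrarily close to $B[\cS]$. If $b$ and $b^*b$ belong to $\cF$, then $[b,L_j]$ is small, because
\begin{equation}\label{EqCommutator}
[b,L]^*[b,L]=L^*b^*bL-(L^*bL)^*b-b^*(L^*bL)+b^*L^*Lb
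\end{equation}
for every $L$.

In the limit we obtain isometries $L_j$, $j\in\Z\setminus\{0\}$, with orthogonal ranges in $F(B,B[\cT])$. The elements $L_j+L_{-j}^*$ lie in $F(B,B[\cS])$, which is a unital subalgebra by Lemma \ref{LemInjective}. This subalgebra therefore contains $S$, and hence $\Js$, unitally.
\end{proof}

\section{Equivariant cones with an infinitesimal complement}\label{Sec4}

We say that a positive contraction $f$ in a \Cs\ $C$ is {\it infinitesimal} if there are $y_k\in C$, $k\in\N$, with $y_k^*y_l=\delta_{k,l}f$. The purpose of this section is the following proposition. It holds for any action of any countable group on a separable exact $\Js$-absorbing \Cs\ $A$.

\begin{proposition}\label{PropCone}
There are an equivariant $*$-homomorphism $\theta:\cone\otimes\cS\to F(A)$, an infinitesimal element $f$ of $F(A)^G\cap\theta(\cone\otimes\cS)'$, and $s\in F(A)$ such that
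\[s^*s=1-\theta(\id\otimes1),\qquad fs=s.\]
\end{proposition}

Let $Q$ be the full unital free product of copies of $\Js$ indexed by $G$, with the shift action, and identify $\Js$ with the copy at $1$. Put $E=Q^{\otimes\infty}$. This algebra absorbs $\Js$, and it maps unitally and equivariantly into the relative commutant of any separable subset of $F(A)$. Let $J\subset E^\omega$ be the ideal of all $(y_n)_n$ with $\lim_{n\to\omega}\sup_\rho\rho(y_n^*y_n)=0$, where $\rho$ runs over the tracial states of $E$.

Recall that self-adjoint elements form a semicircular family if each mixed moment is the sum, over the non-crossing pairings, of the products of the covariances of the pairs. Such a family is realized on a full Fock space by the operators $\ell(\xi)+\ell(\xi)^*$, and the vacuum is a faithful trace on the algebra they generate \cite{VDN}.

\begin{lemma}\label{LemCLT}
There are self-adjoint elements $x_i\in E^\omega$, $i\in\N$, with the following property. For any sequence of extremal tracial states $\rho_n$ of $E$, the elements $\alpha_g(x_i)$ form a semicircular family of variance one with respect to $\rho=\lim_{n\to\omega}\rho_n$, and $\rho(\alpha_g(x_i)\alpha_h(x_j))=0$ for $i\ne j$.
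\end{lemma}
\begin{proof}
Let $\Gamma$ be a countable $G$-invariant group of unitaries of $Q$ which contains a dense subgroup of the unitary group of $\Js$. Let $\mu$ be a fully supported probability measure on $\Gamma$ with $\sum_w\mu(w)^{1/2}<\infty$, and put $\mu_t=(1-2^{-t})\delta_1+2^{-t}\mu$. For $n\in\N$, set $M=5^n$ and give $\{1,\dots,n\}\times\Gamma^M$ the probability measure
\[P(\iota)=\frac1n\prod_{j=1}^M\mu_t(w_j),\qquad\iota=(t,w_1,\dots,w_M).\]
Write $w_\iota=w_1^{(1)}\cdots w_M^{(M)}$. Choose a unitary $z\in\Js$ such that $z$ and $z^2$ have trace zero, and place copies $z_{i,\iota}$ of $z$ in distinct tensor factors beyond the $M$-th. Define
\[x_{i,n}=2^{-1/2}\sum_\iota P(\iota)^{1/2}\left(w_\iota z_{i,\iota}+w_\iota^*z_{i,\iota}^*\right).\]
The series converges absolutely. An extremal trace $\rho$ of $E$ is a product of traces $\sigma_j$ of $Q$. Hence the $\alpha_g(x_{i,n})$ have variance one and are uncorrelated for different $i$.

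We compute $\rho(\alpha_{g_1}(x_{i_1,n})\cdots\alpha_{g_p}(x_{i_p,n}))$ up to errors which tend to $0$ uniformly in $\rho$. Expand the product, and sort the terms by the partition of $\{1,\dots,p\}$ given by equality of $(i_l,\iota_l)$. A partition with a singleton contributes $0$, because of the factor $z$. Since $P\le1/n$, any other partition with a block of size at least three contributes $O(n^{-1/2})$. For a pairing, we may drop the requirement that different pairs have different indices at a cost of $O(n^{-1})$. A pairing of equal $i_l$'s with signs $\epsilon_l=\pm1$ then contributes $2^{-p/2}$ times
\[\EE\Big[\rho\Big(\prod_{l=1}^p\alpha_{g_l}(w_{\iota_l})^{\epsilon_l}\Big)\prod_{\text{pairs }\{l,l'\}}\rho\left(\alpha_{g_l}(z_{i_l,\iota_l})^{\epsilon_l}\alpha_{g_{l'}}(z_{i_l,\iota_l})^{\epsilon_{l'}}\right)\Big],\]
where the indices $\iota$ of the pairs are independent with law $P$.

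Suppose that two of the pairs cross. Deleting all other letters leaves a word
\[W(w,w')=\alpha_g(w)^{\pm1}\alpha_h(w')^{\pm1}\alpha_{g'}(w)^{\pm1}\alpha_{h'}(w')^{\pm1}.\]
No trace $\sigma$ of $Q$ satisfies $|\sigma(W(w,w'))|=1$ for all $w,w'\in\Gamma$. Indeed, all these words would be scalars in the GNS representation. Using the cases $w=1$ and $w'=1$, it would follow that all commutators in $\Gamma$ are scalars there, which is false in the simple algebra $\Js$. By compactness there is $c>0$ with $\iint|\sigma(W)|\,d\mu\,d\mu\le1-c$ for all $\sigma$. Conditionally on the parameters $t$, the tensor factors are independent. In each factor, with probability at least $4^{-n}2^{-p}$, the two crossing pairs are drawn from $\mu$ and the others from $\delta_1$. So the contribution has modulus at most $(1-c4^{-n}2^{-p})^M$, which tends to $0$.

A non-crossing pairing has a pair of neighbours. Their product is $V_\iota=\bigotimes_jV(w_j)$, where $V(w)=\alpha_g(w)^{\pm1}\alpha_h(w)^{\pm1}$. We claim that
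\begin{equation}\label{EqFactor}
\EE\left|\rho(V_\iota U)-\rho(V_\iota)\rho(U)\right|=O(n^{-1}),
\end{equation}
uniformly in $\rho$ and in the unitaries $U=\bigotimes_{j\le M}U_j$. For a unitary $V\in Q$, let $\Delta_j(V)=(1-|\sigma_j(V)|^2)^{1/2}$ be its distance to the scalars in $L^2(\sigma_j)$. Then $\Delta_j(V)\le\Delta_j(VU_j)+\Delta_j(U_j)$. Put $d_j=\int\Delta_j(V(w))^2d\mu(w)$ and $d=\sum_jd_j$. Conditionally on $t$, the left side of (\ref{EqFactor}) is at most
\[\left(1-\EE|\rho(V_\iota)|^2\right)^{1/2}=\Big(1-\prod_j(1-2^{-t}d_j)\Big)^{1/2}\le(2^{-t}d)^{1/2}.\]
On the other hand,
\[\int\Delta_j(V(w)U_j)^2d\mu_t(w)\ge2^{-t}\int\left(\Delta_j(U_j)^2+\Delta_j(V(w)U_j)^2\right)d\mu(w)\ge2^{-t}d_j/2.\]
Thus $\EE|\rho(V_\iota U)|^2\le\exp(-2^{-t}d/2)$ conditionally on $t$, and this includes the case $U=1$. The sum over $t\in\Z$ of $\min\{(2^{-t}d)^{1/2},\,2\exp(-2^{-t}d/4)\}$ is bounded independently of $d$. Averaging over $t$ proves (\ref{EqFactor}).

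Using the trace property and (\ref{EqFactor}), we remove the pairs one at a time. After summing over the signs, a non-crossing pairing contributes the product of the covariances of its pairs, up to $O(n^{-1})$. So the limiting moments are those of a semicircular family.

Let $\chi(t)=\max\{-2,\min\{2,t\}\}$. The moments of $\alpha_g(x_{i,n})$ converge to those of a measure on $[-2,2]$, so $\alpha_g(x_{i,n}-\chi(x_{i,n}))\to0$ in $L^p(\rho_n)$ for every $p<\infty$. By H\"older's inequality, the elements $x_i=(\chi(x_{i,n}))_n$ have the same limiting moments.
\end{proof}

\begin{lemma}\label{LemInfinitesimal}
Fix a unital $*$-homomorphism $E\to F(A)$. The image of any positive contraction $r\in J$ is infinitesimal in $F(A)^\omega$.
\end{lemma}
\begin{proof}
Let $a\in E$ be a positive contraction with $\rho(a)<\delta$ for all tracial states $\rho$. There are finitely many $z_k\in E$ with
\[\Big\|\sum_kz_kz_k^*-1\Big\|<\delta,\qquad\Big\|\sum_kz_k^*az_k\Big\|<2\delta.\]
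Indeed, the pairs of sums which occur here form a convex set. By the theorems of Hahn-Banach and Kaplansky, it is enough to solve $\sum z_kz_k^*=1$ and $\sum z_k^*az_k\le\delta$ in $E^{**}$. On the finite summand this is Dixmier's averaging theorem. On the properly infinite summand take $z_k=m^{-1/2}v_k^*$, where $v_1,\dots,v_m$ are isometries with orthogonal ranges.

Choose distinct positive integers $n(k,i)$ and set
\[w_i=\sum_kz_k^*a^{1/2}\otimes\left(\ell_{n(k,i)}+\ell_{-n(k,i)}^*\right)\in E\otimes_{\min}S.\]
The part $L_i$ which involves the isometries satisfies $L_i^*L_j=\delta_{i,j}a^{1/2}(\sum z_kz_k^*)a^{1/2}$. The other part has norm $\|\sum z_k^*az_k\|^{1/2}$. So $\|w_i^*w_j-\delta_{i,j}a\otimes1\|=O(\delta^{1/2})$.

It remains to extend $E\to F(A)$ to $E\otimes_{\min}S$, for we can then apply this estimate to a representing sequence of $r$. Since $S$ and $A$ are exact and $S\subset\Js^\omega$, we have
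\[A^\omega\otimes_{\min}S\subset(A\otimes_{\min}S)^\omega,\qquad A\otimes_{\min}S\subset(A\otimes\Js)^\omega.\]
The diagonal embedding of $A$ extends to $A\otimes\Js\to A^\omega$. A diagonal argument thus extends the inclusion of any separable $D\subset A^\omega$ to a $*$-homomorphism $D\otimes_{\min}S\to A^\omega$. Apply this to the algebra generated by $A$ and a separable lift of the image of $E$ to $A^\omega\cap A'$, and pass to $F(A)$ using the exactness of $S$.
\end{proof}

We shall twice use the following estimate to make covariances equal. Let $m$ be a prime and $\mathbf e(t)=\exp(2\pi\sqrt{-1}\,t/m)$. If $m$ does not divide $k$, the matrix $(\mathbf e(kij))_{i,j\le m}$ has norm $m^{1/2}$. Hence, for contractions $a_i$ and $b_j$,
\begin{equation}\label{EqFourier}
\Big\|m^{-2}\sum_{i,j=1}^m\mathbf e(kij)\,a_ib_j\Big\|\le m^{-1/2}.
\end{equation}

\begin{lemma}\label{LemInvariant}
Let $r$ be infinitesimal in $F(A)$, and let $D$ be a separable $G$-subalgebra of $F(A)$. Then there are an infinitesimal element $f$ of $F(A)^G\cap D'$ and $s\in F(A)$ with $s^*s=r$ and $fs=s$.
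\end{lemma}
\begin{proof}
Fix a prime $m$, a finite set $\Lambda\subset G$ containing $1$, and non-zero orthogonal positive elements $z_0,z_1\in\Js$. Reserve one tensor factor of $E$ for each triple $(i,j,g)$ with $i,j\le m$, $i\ne j$ and $g\in\Lambda$. Define elementary tensors $e_1,\dots,e_m$ as follows: in that factor, $e_i$ has the entry $z_0$, $e_j$ has the entry $\alpha_g^{-1}(z_1)$, and the others have the entry $1$. These positive elements are full in $E$, and $e_i\alpha_g(e_j)=0$ for all such triples.

Choose $n$ with $[1]\le n[e_i]$ for all $i$, and a positive element $b\in\Js\subset E$ of norm one with $(n+1)[b]\le[1]$. By almost unperforation $b\precsim e_i$. Put $a=\min\{1,4(b-1/4)_+\}$ and $a_0=(b-1/2)_+$. Then $a_0$ is full, $aa_0=a_0$, and there are $t_i\in\overline{e_iE}$ with $t_i^*t_i=a$. In $E\otimes_{\max}E\cong E$ set
\[s_k=m^{-1}\sum_{i,j=1}^m\mathbf e(kij)\,t_i\otimes t_j,\qquad k=1,\dots,m.\]
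For $g\in\Lambda$,
\[s_k^*\alpha_g(s_l)=m^{-2}\sum_{i,j}\mathbf e((l-k)ij)\ t_i^*\alpha_g(t_i)\otimes t_j^*\alpha_g(t_j).\]
For $k\ne l$ this has norm at most $m^{-1/2}$ by (\ref{EqFourier}). For $k=l$ it does not depend on $k$, and $s_k^*s_k=a\otimes a$.

Map this algebra equivariantly into $F(A)\cap D'$. Every separable subalgebra of $F(A)$ commutes with a unital copy of $\Js$, so the Cuntz semigroup of $F(A)$ is almost unperforated. As $r$ is infinitesimal and $a_0\otimes a_0$ is full, we get $r\precsim a_0\otimes a_0$. Hence there is a contraction $v\in F(A)$ with $v^*s_1^*s_1v=(r-1/m)_+$. The $\varepsilon$-test now gives contractions $s_k\in F(A)\cap D'$, $k\in\N$, and $v\in F(A)$ such that
\[s_k^*\alpha_g(s_l)=\delta_{k,l}\,s_1^*\alpha_g(s_1)\quad(g\in G),\qquad v^*s_1^*s_1v=r.\]

Let $C$ be the unital $G$-algebra generated by the $s_k$, and $C_1$ its hereditary subalgebra generated by the $\alpha_g(s_1s_1^*)$. The closed right ideals spanned by $\bigcup_g\alpha_g(s_k)C$ are mutually orthogonal, and $\alpha_g(s_1)c\mapsto\alpha_g(s_k)c$ is an equivariant unitary between them. So there is an equivariant $*$-homomorphism $\pi:\K\otimes C_1\to C$ with
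\[\pi\left(e_{k,l}\otimes\alpha_g(s_1)c\,\alpha_h(s_1)^*\right)=\alpha_g(s_k)c\,\alpha_h(s_l)^*.\]
By \cite[1.4]{Kas}, $C_1$ has an asymptotically invariant approximate unit $(h_n)_n$. The elements $f=(h_n)_n$ and $y_k=(\pi(e_{k,1}\otimes h_n^{1/2}))_n$ of $C^\omega$ are invariant, and they satisfy $y_k^*y_l=\delta_{k,l}f$ and $fs_1=s_1$. Move them into $F(A)\cap D'$ by the $\varepsilon$-test, and put $s=s_1v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropCone}]
Let $\cT_0$ be the universal $G$-algebra of a Fock system $(v_i)_{i\in\N}$, with no condition on the covariances $\kappa_i$. Let $\cS_0$ be the unital $G$-subalgebra generated by the $v_i+v_i^*$. For each trace $\rho$ in Lemma \ref{LemCLT}, the Fock space realization of the family $(\alpha_g(x_i))$ gives a representation of $\cT_0$. The common kernel of the GNS representations of these traces is $J$. Hence $v_i+v_i^*\mapsto x_i+J$ defines a unital equivariant $*$-homomorphism $\cS_0\to E^\omega/J$.

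Let $E_1\subset E^\omega$ be the unital $G$-algebra generated by the $x_i$. We apply the $\varepsilon$-test to a quasicentral asymptotically invariant approximate unit of $J\cap E_1$ \cite[1.4]{Kas}. This gives an invariant positive contraction $r\in J\cap E_1'$ which acts as a unit on $J\cap E_1$. The formula $h\otimes(y+J)\mapsto h(1-r)y$ then yields an equivariant $*$-homomorphism $\cone\otimes\cS_0\to E^\omega$ which sends $\id\otimes1$ to $1-r$. By Lemma \ref{LemInfinitesimal} and the $\varepsilon$-test, we obtain such a map into $F(A)$, with $r$ infinitesimal in $F(A)$.

Next we pass from $\cS_0$ to $\cS$. For a prime $m$ and $k\in\Z\setminus\{0\}$, put $\ell_{k,m}=m^{-1}\sum_{i,j\le m}\mathbf e(kij)v_iv_j$. Then
\[\ell_{k,m}^*\alpha_g(\ell_{l,m})=m^{-2}\sum_{i,j}\mathbf e((l-k)ij)\,\kappa_i(g)\kappa_j(g).\]
For $k=l$ this is the central positive element $(m^{-1}\sum_i\kappa_i(g))^2$. For $k\neq l$ it tends to $0$ as $m\to\infty$, by (\ref{EqFourier}). Furthermore, the element
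\[m^{-1}\sum_{i,j}\mathbf e(kij)\left((v_i+v_i^*)(v_j+v_j^*)-\delta_{i,j}\right)\in\cS_0\]
differs from $\ell_{k,m}+\ell_{-k,m}^*$ by $m^{-1}\sum\mathbf e(kij)v_iv_j^*$, which has norm $m^{-1/2}$ for $m>|k|$. So there is a unital equivariant $*$-homomorphism $\cT\to\cT_0^\omega$ which maps $\cS$ into $\cS_0^\omega$. The $\varepsilon$-test gives $\theta$ with $\theta(\id\otimes1)=1-r$, and Lemma \ref{LemInvariant} gives $f$ and $s$.
\end{proof}

\section{$\Js$-absorption of regular extensions}\label{Sec5}

The element $s$ of Proposition \ref{PropCone} commutes with $A$ but need not commute with $B$. We repair this at the price of replacing $s^*s$ by products of its commuting copies. The next proposition plays the role of the equivariant property (SI) in \cite[Proposition 5.1]{Sat}.

\begin{proposition}\label{PropSI}
Let $C$ be a separable unital $G$-algebra. Suppose that positive contractions $r,f\in C^G$ and elements $y_k\in C^G$, $s\in C$ satisfy
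\[y_k^*y_l=\delta_{k,l}f\quad(k,l\in\N),\qquad s^*s=r,\qquad fs=s.\]
Let $K\subset\Cinf$ be the unital \Cs\ generated by all $y_k^{(j)}$. Then, for any finite set $\cF\subset B$ and $\varepsilon>0$, there are a convex combination $R$ of the products $R_M=r^{(1)}\cdots r^{(M)}$, an infinitesimal element $f'$ of $K^\omega$ which belongs to $K$, and $V\in B[\Cinf]$ such that
\[\|V\|\le2,\quad\|f'V-V\|<\varepsilon,\quad\|[V,b]\|<\varepsilon,\quad\|(V^*V-R)b\|<\varepsilon\qquad(b\in\cF).\]
\end{proposition}
\begin{proof}
We first show that $d\,[f^{(1)}+\dots+f^{(M)}]\le[1]$ in $K$ for all $d$ and $M$. There is a $*$-homomorphism $\pi:\cone\otimes\K\to C$ with $\pi(\id\otimes e_{k,l})=y_ky_l^*$. For $\delta>0$, let $h\in\cone$ be a positive contraction equal to $1$ on $[\delta,1]$, and put $e=1-\sum_{k\le d}\pi(h\otimes e_{k,k})$. Then $d\,[(f-\delta)_+]+[e]\le[1]\le2[e]$. By induction, $x=f^{(2)}+\dots+f^{(M)}$ satisfies $2d\,[x]\le[1]$ in the factors after the first. So $d\,[x]\le2d\,[e^{(1)}x]\le[e^{(1)}]$, and the assertion follows as $\delta\to0$.

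Let $I$ be the ideal of $K$ generated by the $f^{(j)}$. By the above, $I$ has an approximate unit of positive contractions $x$ with the following property:
\begin{equation}\label{EqRoom}
\text{for each $d$ there are $q_1,\dots,q_d\in I$ with $q_i^*q_j=\delta_{i,j}x$.}
\end{equation}
Such an $x$ is infinitesimal in $K^\omega$. Let $\cY$ be the closed span of $I\cdot B[\Cinf]$.

We may assume that $\cF$ consists of elements $au_k$. Let $\cF'=\cF\cup\{b^*b\ |\ b\in\cF\}$. We claim that there are $R$ and $Y_1,\dots,Y_d\in\cY$ which satisfy, up to arbitrarily small errors in norm,
\begin{equation}\label{EqClaim}
\sum_iY_i^*bY_i=Rb,\qquad\sum_iY_i^*Y_ib=Rb\qquad(b\in\cF'),\qquad\sum_iY_i^*Y_i\le1.
\end{equation}
Granting this, take $x$ as in (\ref{EqRoom}) with $xY_i$ close to $Y_i$, and put $V=\sum_iq_iY_i\in\cY$. Since $K$ commutes with $B$, we have $V^*bV=\sum_iY_i^*bxY_i$ for $b\in B+\C1$. Since $R$ commutes with $B$, the identity (\ref{EqCommutator}) shows that $[V,b]$ is small for $b\in\cF$. Another member of the approximate unit serves as $f'$.

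The conditions (\ref{EqClaim}) are convex. By the Hahn-Banach theorem it suffices to solve them up to weakly small errors, in a given representation of $(B,\Cinf)$ on a separable space $H$. For $c\in C$, let $\bar c$ be the weak limit of $c^{(j)}$ as $j\to\omega$. It lies in the center of $(\Cinf)''$. For a unitary $w\in C$, put $\kappa_w(g)=\overline{w^*\alpha_g(w)}$. Choose a dense sequence $(w_t)_t$ of unitaries of $C$. Then
\begin{equation}\label{EqLazy}
p_g=\lim_{n\to\infty}\prod_{t=1}^n\left(\frac{1+\kappa_{w_t}(g)}2\right)^n
\end{equation}
exists strongly and is the projection onto the vectors fixed by all $\kappa_w(g)$. Since $|\alpha_g(w)-w|^2=2-2\,{\rm Re}\,w^*\alpha_g(w)$, we have
\begin{equation}\label{EqRange}
p_gH=\left\{\xi\in H\ \middle|\ \lim_{j\to\omega}\|(\alpha_g(c)-c)^{(j)}\xi\|=0\text{ for all }c\in C\right\}.
\end{equation}
This description gives $p_1=1$, $p_{g^{-1}}=p_g$, $p_gp_h\le p_{gh}$ and $\alpha_k(p_g)=p_{kgk^{-1}}$. These relations imply that $p_gu_g$ commutes with the von Neumann algebra $\cX$ generated by the $p_h$.

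Expand the product in (\ref{EqLazy}) and place the unitaries in different tensor factors. This shows that $g\mapsto p_g$ is a pointwise weak limit of convex combinations of functions $g\mapsto w^*\alpha_g(w)$, with unitaries $w\in\Cinf$ which can be taken in the factors beyond any given one. The corresponding averages of $b\mapsto w^*bw$ converge to $\Phi$. So $(\cX,p)$ is an isotropy datum.

Now consider the elements $W=s^{(j)}w$ with such $w$. By (\ref{EqRange}) we have $\overline{s^*\alpha_g(s)}\,p_g=\bar rp_g$. Hence $g\mapsto\bar rp_g$ is a pointwise weak limit of convex combinations of the functions $g\mapsto W^*\alpha_g(W)$. Let $R_\infty$ be the strong limit of the decreasing sequence $R_M$. Both $\bar r$ and $R_\infty$ commute with $B$ and $N$, and $\bar rR_\infty=R_\infty$ because $(1-r^{(j)})R_\infty\le R_{j-1}-R_j$. For $\zeta$ as in Proposition \ref{PropWeights}, put
\[Y=\sum_g\alpha_g(W)\,\zeta_g\,R_\infty^{1/2}.\]
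As $f^{(j)}\alpha_g(W)=\alpha_g(W)$, Kaplansky's theorem shows that $Y$ is a bounded $*$-strong limit of elements of $\cY$. For $a\in A+\C1$,
\[Y^*au_kY=R_\infty^{1/2}\,a\sum_{g,h}\zeta_g\,\alpha_g\left(W^*\alpha_{g^{-1}kh}(W)\right)\alpha_k(\zeta_h)\,u_k\,R_\infty^{1/2}.\]
Along the convex combinations above, these operators converge weakly to $R_\infty a\gamma_k(\zeta)u_k$. Since $\gamma_k(\zeta)\to1$ and $R_M\to R_\infty$, the claim follows.
\end{proof}

By a {\it $\Js$-cone} in $F(B)$ we mean a $*$-homomorphism $\varphi:\cone\otimes\Js\to F(B)$. Its {\it support} is $\varphi(\id\otimes1)$.

\begin{lemma}\label{LemFinish}
\begin{enumerate}
\item Given finitely many commuting $\Js$-cones, there is a $\Js$-cone which commutes with them and whose support acts as a unit on them. It can be chosen to commute with a given separable subset of their relative commutant.
\item Suppose that $\varphi$ is a $\Js$-cone with support $q$, that $f$ is infinitesimal in the relative commutant of $\varphi$, and that $v\in F(B)$ satisfies $v^*v=1-q$ and $fv=v$. Then $B$ absorbs $\Js$.
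\end{enumerate}
\end{lemma}
\begin{proof}
(i) The cones define a $*$-homomorphism on a tensor power of the unitization of $\cone\otimes\Js$. Let $D$ be the kernel of the character of this tensor power. It has a finite composition series with $\Js$-absorbing subquotients, so $D\cong D\otimes\Js^{\otimes\infty}$. If $(e_n)_n$ is an approximate unit of the first factor, then $h\otimes x\mapsto(h(e_n)\otimes x^{(n)})_n$ maps into $D^\omega\cap D'$, and its support acts as a unit on $D$. Now apply the $\varepsilon$-test.

(ii) Fix $n$, and write $d_\tau$ for the dimension function of $\Js$. By \cite[Proposition 5.1]{RW}, $I_{n,n+1}$ maps unitally into a unital \Cs\ if and only if there is an order zero contraction $\phi$ from $M_n$ into it with $1-\phi(1)\precsim(\phi(e_{1,1})-\delta)_+$ for some $\delta>0$. Applying this to $\Js$ and a large multiple of $n$, we find an order zero contraction $\psi:M_n\to\Js$ such that $w=1-\psi(1)$ and $e=(\psi(e_{1,1})-1/2)_+$ satisfy $d_\tau(w)<d_\tau(e)/2$. Choose positive elements $z,e'\in\Js$ of norm one with $d_\tau(z)<d_\tau(e')<d_\tau(e)/2$. By strict comparison, $e'\oplus w\precsim e$ in $\Js$ and $z\otimes1\precsim1\otimes e'$ in $\Js\otimes\Js$.

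Let $y_k$ commute with $\varphi$ and satisfy $y_k^*y_l=\delta_{k,l}f$, and define $\pi:\cone\otimes\K\to F(B)$ by $\pi(\id\otimes e_{k,l})=y_ky_l^*$. Represent $\Js$ unitally on $\ell^2(\N)$ so that $z$ fixes the first basis vector, and let $(a_m)_m$ be an approximate unit of $\K$ which is quasicentral for $\Js$. The formula
\[\varphi_1(h\otimes x)=\left(\pi\left(h(\id\otimes a_m)(1\otimes x)\right)\right)_m\]
and the $\varepsilon$-test give a $\Js$-cone which commutes with $\varphi$ and satisfies $\varphi_1(\id\otimes z)y_1v=y_1v$. Since $(y_1v)^*y_1v=1-q$, we get $1-q\precsim\varphi_1(\id\otimes z)$.

Apply (i) to $\varphi$ and $\varphi_1$ to obtain a $\Js$-cone $\varphi_2$ with support $q_2$. Let $h(t)=(2t-1)_+$. Since $q_2$ acts as a unit on both cones,
\[1-q_2\le1-q\precsim\varphi_1(\id\otimes z)\precsim\varphi_1(\id\otimes1)\varphi_2(\id\otimes e')\le\varphi_2(h\otimes e').\]
For the order zero map $\phi(x)=\varphi_2(\id\otimes\psi(x))$ we conclude that
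\[1-\phi(1)\le2(1-q_2)+\varphi_2(h\otimes w)\precsim\varphi_2(h\otimes e)\precsim(\phi(e_{1,1})-1/4)_+.\]
Thus $I_{n,n+1}$ maps unitally into $F(B)$ for every $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
By Lemma \ref{LemReduction} we may assume (\ref{EqSetting}). Take $\theta$, $f$ and $s$ from Proposition \ref{PropCone}, let $y_k\in F(A)^G$ be the elements commuting with $\theta$ which show that $f$ is infinitesimal, and put $r=s^*s$. The map $\theta$ induces a $*$-homomorphism $\cone\otimes B[\cS]\to B^\omega$ whose range commutes with the $y_k$. By Proposition \ref{PropCentral} and the $\varepsilon$-test, there is a $\Js$-cone in $F(B)$ with support $1-r$ which commutes with the $y_k$.

Let $C\subset F(A)$ be the unital $G$-algebra generated by $s$ and the $y_k$. We reindex $C$ and the $\Js$-cone together, infinitely many times. This gives a unital equivariant $*$-homomorphism $\Cinf\to F(A)$ and mutually commuting $\Js$-cones $\varphi_j$ with supports $1-r^{(j)}$, all of which commute with the image of $K$ in $F(B)$.

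Given $\cF$ and $\varepsilon$, take $R$, $f'$ and $V$ from Proposition \ref{PropSI}, and regard $V$ as an element of $B^\omega$. Suppose that $R$ involves only $r^{(1)},\dots,r^{(M)}$. Lemma \ref{LemFinish} (i) gives a $\Js$-cone $\varphi$ which commutes with $K$ and whose support $q$ acts as a unit on $\varphi_1,\dots,\varphi_M$. Then $(1-q)R=1-q$. So $v=V(1-q)^{1/2}$ satisfies
\[\|v\|\le2,\quad\|f'v-v\|<\varepsilon,\quad\|[v,b]\|<\varepsilon,\quad\|(v^*v-(1-q))b\|<\varepsilon\qquad(b\in\cF).\]
The $\varepsilon$-test, applied to $\varphi$, $v$, $f'$ and the elements in (\ref{EqRoom}) for $f'$, yields the hypotheses of Lemma \ref{LemFinish} (ii). Hence $B$ absorbs $\Js$.
\end{proof}

We give one application in which the regular subalgebra is not the coefficient algebra. For the terminology see \cite{Fow}. No amenability of the ordered group is assumed.

\begin{corollary}
Let $A$ be a separable $\Js$-absorbing \Cs, and $X$ a compactly aligned product system of separable $A$-correspondences over a countable quasi-lattice ordered group $(G,P)$. Then every nuclear quotient of the Nica-Toeplitz algebra of $X$ absorbs $\Js$. In particular, if $A$ is also nuclear, the Toeplitz and Cuntz-Pimsner algebras of every separable $A$-correspondence absorb $\Js$.
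\end{corollary}
\begin{proof}
The Nica-Toeplitz algebra is graded by $G$, so its core, the fibre at $1$, is a regular subalgebra. The core is the inductive limit of the algebras $D_\Lambda$ spanned by the images of $\K(X_p)$, $p\in\Lambda$, where $\Lambda\subset P$ is finite and closed under the existing suprema. If $p$ is minimal in $\Lambda$, then $D_{\Lambda\setminus\{p\}}$ is an ideal of $D_\Lambda$, and the corresponding quotient is a quotient of $\K(X_p)$. The latter is stably isomorphic to an ideal of $A$. So the core absorbs $\Js$, and Theorem \ref{ThmMain} applies. For $P=\N$ and nuclear $A$, the Toeplitz algebra is nuclear \cite[Section 4.6]{BO}.
\end{proof}

\begin{remark}\label{RemSharp}
Regularity cannot be dropped from Theorem \ref{ThmMain}: the nuclear \Cs\ $\K+\Js$ contains $\Js$ unitally and has an elementary ideal.

Nor can nuclearity be weakened to exactness. Let $\F_2$ act on $A=\bigotimes_{\F_2}\Js$ by the Bernoulli shift, and let $M$ be the II$_1$-factor generated by the exact \Cs\ $A\rtimes_r\F_2$. The conjugation representation of $\F_2$ on $L^2(M)\ominus\C$ is weakly contained in the regular representation. So $M$ has no non-trivial central sequences, and $A\rtimes_r\F_2$ does not absorb $\Js$.

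It follows that $F(A)^{\F_2}$ contains no unital copy of $\Js$, as was shown in \cite{GL}. Yet $A$ is regular in the nuclear \Cs\ $B=(A\otimes C(\partial\F_2))\rtimes\F_2$. Thus the central copy of $\Js$ given by Theorem \ref{ThmMain} cannot in general be represented by sequences in $A$.

We do not know whether regularity can be weakened to quasi-regularity, where $B$ is generated by $A$-bimodules which are finitely generated on both sides.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{Ab} F. Abadie, {\it Enveloping actions and Takai duality for partial actions}, J. Funct. Anal. 197 (2003).

\bibitem{AD} C. Anantharaman-Delaroche, {\it Action moyennable d'un groupe localement compact sur une alg\`ebre de von Neumann}, Math. Scand. 45 (1979).

\bibitem{BO} N. P. Brown and N. Ozawa, {\it $\mathrm C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

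\bibitem{Ex} R. Exel, {\it Noncommutative Cartan subalgebras of $\mathrm C^*$-algebras}, New York J. Math. 17 (2011).

\bibitem{Fow} N. J. Fowler, {\it Discrete product systems of Hilbert bimodules}, Pacific J. Math. 204 (2002).

\bibitem{Ga} E. Gardella, {\it Equivariant $\Js$-stability for amenable actions}, arXiv:2611.00995.

\bibitem{GGNV} E. Gardella, S. Geffen, P. Naryshkin and A. Vaccaro, {\it Dynamical comparison and $\Js$-stability for crossed products of simple $\mathrm C^*$-algebras}, Adv. Math. 438 (2024).

\bibitem{GHV} E. Gardella, I. Hirshberg and A. Vaccaro, {\it Strongly outer actions of amenable groups on $\Js$-stable nuclear $\mathrm C^*$-algebras}, J. Math. Pures Appl. 162 (2022).

\bibitem{GL} E. Gardella and M. Lupini, {\it Group amenability and actions on $\Js$-stable $\mathrm C^*$-algebras}, Adv. Math. 389 (2021).

\bibitem{Haa} U. Haagerup, {\it Quasitraces on exact $\mathrm C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).

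\bibitem{HW} I. Hirshberg and W. Winter, {\it Rokhlin actions and self-absorbing $\mathrm C^*$-algebras}, Pacific J. Math. 233 (2007).

\bibitem{Kas} G. G. Kasparov, {\it Equivariant KK-theory and the Novikov conjecture}, Invent. Math. 91 (1988).

\bibitem{Kir} E. Kirchberg, {\it Central sequences in $\mathrm C^*$-algebras and strongly purely infinite algebras}, Abel Symp. 1, Springer, 2006.

\bibitem{KR2} E. Kirchberg and M. R\o rdam, {\it Purely infinite $\mathrm C^*$-algebras: ideal-preserving zero homotopies}, Geom. Funct. Anal. 15 (2005).

\bibitem{KR} E. Kirchberg and M. R\o rdam, {\it Central sequence $\mathrm C^*$-algebras and tensorial absorption of the Jiang-Su algebra}, J. Reine Angew. Math. 695 (2014).

\bibitem{MS3} H. Matui and Y. Sato, {\it Strict comparison and $\Js$-absorption of nuclear $\mathrm C^*$-algebras}, Acta Math. 209 (2012).

\bibitem{MS2} H. Matui and Y. Sato, {\it $\Js$-stability of crossed products by strongly outer actions II}, Amer. J. Math. 136 (2014).

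\bibitem{Na} N. Nawata, {\it Picard groups of certain stably projectionless $\mathrm C^*$-algebras}, J. Lond. Math. Soc. 88 (2013).

\bibitem{OAI1} OpenAI, {\it Equivariant Jiang-Su stability for amenable actions in the unital stably finite case}, preprint, 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI, {\it Nuclear dimension and Jiang-Su stability without elementary subquotients}, preprint, 2026, github.com/openai/math.

\bibitem{Oz} N. Ozawa, {\it Amenability for unitary groups of simple monotracial $\mathrm C^*$-algebras}, arXiv:2307.08267.

\bibitem{Rob} L. Robert, {\it Classification of inductive limits of 1-dimensional NCCW complexes}, Adv. Math. 231 (2012).

\bibitem{Ror} M. R\o rdam, {\it The stable and the real rank of $\Js$-absorbing $\mathrm C^*$-algebras}, Internat. J. Math. 15 (2004).

\bibitem{RW} M. R\o rdam and W. Winter, {\it The Jiang-Su algebra revisited}, J. Reine Angew. Math. 642 (2010).

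\bibitem{Sat} Y. Sato, {\it Actions of amenable groups and crossed products of $\Js$-absorbing $\mathrm C^*$-algebras}, Adv. Stud. Pure Math. 80 (2019).

\bibitem{Sh} D. Shlyakhtenko, {\it $A$-valued semicircular systems}, J. Funct. Anal. 166 (1999).

\bibitem{Sp} R. Speicher, {\it A non-commutative central limit theorem}, Math. Z. 209 (1992).

\bibitem{Sz} G. Szab\'o, {\it Equivariant property (SI) revisited}, Anal. PDE 14 (2021).

\bibitem{SW} G. Szab\'o and L. Wouters, {\it Equivariant property Gamma and the tracial local-to-global principle for $\mathrm C^*$-dynamics}, Anal. PDE 18 (2025).

\bibitem{Tak} T. Takeishi, {\it On nuclearity of $\mathrm C^*$-algebras of Fell bundles over \'etale groupoids}, Publ. Res. Inst. Math. Sci. 50 (2014).

\bibitem{TW1} A. S. Toms and W. Winter, {\it Strongly self-absorbing $\mathrm C^*$-algebras}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{TW2} A. S. Toms and W. Winter, {\it $\Js$-stable ASH algebras}, Canad. J. Math. 60 (2008).

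\bibitem{VDN} D. V. Voiculescu, K. J. Dykema and A. Nica, {\it Free random variables}, CRM Monogr. Ser. 1, Amer. Math. Soc., 1992.

\bibitem{Wo} L. Wouters, {\it Equivariant $\Js$-stability for single automorphisms on simple $\mathrm C^*$-algebras with tractable trace simplices}, arXiv:2105.04469.

\end{thebibliography}
\end{document}
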